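\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theoremintro}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{definition}{\begin{trivlist}\item[\hskip\labelsep{\bfseries Definition:}]}{\end{trivlist}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\title{An elementary proof that finite vertex transitive graphs with large diameter scale to tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Benjamini, Finucane and Tessera proved that finite, connected, vertex transitive graphs with $|X_n|\to\infty$ and $|X_n|=O(\diam(X_n)^q)$ subconverge, once rescaled by their diameter, to a torus with an invariant Finsler metric. They asked for a proof that avoids the Breuillard--Green--Tao structure theorem for approximate groups. We give a short one, for every $q$ and with no assumption on the degree. It uses linear algebra, the pigeonhole principle and basic commutator identities. Its starting point is that a product of operators averaging over balls of dyadic radii is extremely close to an operator of bounded rank. The proof also shows that the torus has dimension at most $q$.
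\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Scaling limits of graphs with large diameter}

A graph is {\em vertex transitive} when its automorphism group has a single orbit of vertices. Given finite connected graphs $X_n$, divide the graph distance on each of them by its diameter. If the resulting metric spaces converge in the Gromov--Hausdorff sense, their limit is called the {\em scaling limit} of $(X_n)$. By a {\em torus with an invariant Finsler metric} we mean the quotient of a finite dimensional normed space by a lattice, with the quotient distance.

The purpose of this paper is to give an elementary proof of the main theorem of \cite{BFT}.

\begin{theoremintro}[Benjamini--Finucane--Tessera]\label{thm:main}
Let $q>0$, and let $X_n$ be finite, connected, vertex transitive graphs with $|X_n|\to\infty$ and $|X_n|=O(\diam(X_n)^q)$. Then some subsequence of $(X_n)$ has a scaling limit, and this limit is a finite dimensional torus with an invariant Finsler metric.
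\end{theoremintro}

One more paragraph gives the sharp bound on the dimension. It was proved in \cite{BFT} for graphs of bounded degree, and by Tessera and Tointon \cite{TT1} in general.

\begin{theoremintro}\label{thm:dim}
In Theorem~\ref{thm:main}, the torus can be taken of dimension at most $q$.
\end{theoremintro}

\subsection{Earlier proofs, and an outline of this one}

The proof in \cite{BFT} first reduces the problem to virtually nilpotent groups, using the structure theorem of Breuillard, Green and Tao \cite{BGT}. Compactness comes from the fact that doubling at one scale persists at all larger scales, a further consequence of that theorem \cite{BT}. The limit is then identified through ultralimits of isometry groups and the theory of transformation groups \cite{MZ}. The later treatments that we know of \cite{Br,TT1,TT2} also rest on \cite{BGT}, and finding a proof that does not is posed as an open question in \cite[\S1.2]{BFT}.

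We keep the route of \cite{BFT}, from nilpotent groups to abelian groups to tori, but use none of these tools.

\begin{itemize}
\item We construct a bump function $v$ on the graph whose nearby translates lie within $|X|^{-2}$ of a space of bounded dimension. (On a long cycle, $v$ is very smooth, and one should think of the span of its first few derivatives.) By the pigeonhole principle, many automorphisms are close to the identity on this space. Their iterated commutators move $v$ so little that even a product of $|X|$ of them cannot move it off its support. This gives a subgroup that has a coarsely dense orbit and is nilpotent modulo automorphisms of small displacement.

\item Doubling at a single scale lets us assume that this subgroup has boundedly many generators. Its commutator subgroup then displaces vertices by much less than the diameter.

\item The graph is now approximated by an image of $\Z^K$ with $K$ bounded, and the limit is a quotient of $\R^K$.
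\end{itemize}

The closest earlier work for the first step is the finitary Gromov theorem of Shalom and Tao \cite{ST}, which builds on Kleiner \cite{Kl} and Colding--Minicozzi \cite{CM}; see also \cite{LM} for finite groups. From \cite{ST} we borrow the plan of finding an approximate representation of bounded dimension, passing to elements near the identity, and using the contraction of commutators, an idea that goes back to Bieberbach's proof of Jordan's theorem. The reduction to boundedly many generators, and the use of a stabilizing chain to obtain normality, have counterparts in \cite[\S4]{ST}. Measuring group elements by their effect on a convolution is familiar from Gleason's work on Hilbert's fifth problem (see \cite{Tao}). The second step is the usual square root distortion of commutators, used for the same purpose in \cite[\S4]{BT}.

What appears to be new is Lemma~\ref{lem:bump}, which takes the place of Kleiner's theory of harmonic functions, and the direct passage from it to the lower central series. Solvable groups and induction on the degree of growth are thereby avoided.

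\subsection{Organization}

Section~\ref{sec:prelim} collects standard facts and a lemma on metrics on tori. Section~\ref{sec:proofs} contains the proofs: the three steps above occupy Sections~\ref{sec:nilpotent}, \ref{sec:abelian} and~\ref{sec:torus}, and Theorem~\ref{thm:dim} is proved in Section~\ref{sec:dim}. Section~\ref{sec:further} contains a remark and two questions.

\medskip

\noindent{\bf Notation:} Throughout, $X$ is a finite, connected, vertex transitive graph of diameter $D$, with a base vertex $e$ and automorphism group $G$. We write $B(x,t)$ for a closed ball and set $B(t)=B(e,t)$. The {\em length} of $g\in G$ is $|g|=d(e,ge)$. Thus
$$|gh|\le |g|+|h|,\qquad |g^{-1}|=|g|,\qquad d(ge,he)=|g^{-1}h|.$$
Since $X$ is connected, the elements of length at most $1$ generate $G$. The group $G$ acts by isometries on the real Hilbert space $\ell^2(X)$. Constants implied by $O_p(\cdot)$ depend only on $p$.

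\section{Preliminaries}\label{sec:prelim}

\subsection{Commutators}\label{sec:comm}

Write $[g,h]=g^{-1}h^{-1}gh$. The lower central series of a group $\Gamma$ is given by $\gamma_1(\Gamma)=\Gamma$ and $\gamma_{j+1}(\Gamma)=[\Gamma,\gamma_j(\Gamma)]$. For a generating set $S$ of $\Gamma$, put
$$S^{[1]}=S,\qquad S^{[j+1]}=\{[s,c]:\ s\in S,\ c\in S^{[j]}\}.$$
We use two textbook facts \cite[Chapter 5]{MKS}.
\begin{itemize}
\item The subgroup $\gamma_j(\Gamma)$ is the normal closure of $S^{[j]}$. In particular, $S^{[j]}$ generates $\gamma_j(\Gamma)$ modulo $\gamma_{j+1}(\Gamma)$.
\item The commutator induces a bilinear map of abelian groups
$$\Gamma/\gamma_2(\Gamma)\ \times\ \gamma_j(\Gamma)/\gamma_{j+1}(\Gamma)\ \longrightarrow\ \gamma_{j+1}(\Gamma)/\gamma_{j+2}(\Gamma).$$
\end{itemize}
If $S\subset G$ consists of elements of length at most $t$, then by induction the elements of $S^{[j]}$ have length at most $4^jt$.

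\subsection{Gromov--Hausdorff limits and metrics on tori}\label{sec:GH}

We need two standard facts about compact metric spaces $Y_n$ and $Y$ \cite[\S\S2.5, 7.3, 7.5]{BBI}. First, suppose that a set $Q$ maps to $Y_n$ and to $Y$ with $\eps_n$-dense images, that the two distances pulled back to $Q$ differ by at most $\eps_n$, and that $\eps_n\to0$. Then $Y_n$ converges to $Y$. Second, a compact limit of geodesic spaces is geodesic. Filling in the edges, we see that a scaling limit of graphs whose diameters tend to infinity is geodesic.

The next lemma is well known (see \cite{Ber} for a much more general result, and \cite[\S2.2]{BFT} for a different argument). We include a proof.

\begin{lemma}\label{lem:finsler}
Let $\nu:\R^K\to[0,\infty)$ be even and subadditive, with $\nu(x)\le C\|x\|_1$ for some $C$. Let $\Lambda$ be the closed subgroup $\nu^{-1}(0)$. Assume that $\R^K/\Lambda$ is compact, and that the metric $\nu(y-x)$ on it is geodesic. Let $U$ be a complement of the largest vector subspace contained in $\Lambda$. Then $\Lambda'=\Lambda\cap U$ is a lattice in $U$, and there is a norm on $U$ such that
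$$\nu(x)=\min_{z\in\Lambda'}\|x-z\|\qquad(x\in U).$$
Hence $\R^K/\Lambda=U/\Lambda'$ is a torus of dimension $\dim U$ with an invariant Finsler metric.
\end{lemma}

\begin{proof}
The subgroup $\Lambda'$ is closed and contains no line, so it is discrete. It is a lattice because $U/\Lambda'=\R^K/\Lambda$ is compact.

For $x\in U$ and $0<s<t$, subadditivity gives $\nu(tx)\le (t/s)\nu(sx)+Cs\|x\|_1$. Letting $s\to0$, we see that
$$\|x\|:=\lim_{s\to0^+}\frac{\nu(sx)}{s}=\sup_{t>0}\frac{\nu(tx)}{t}$$
exists and is finite. This is a seminorm. It is a norm because $\Lambda'$ contains no line, and $\nu(x)=\nu(x-z)\le\|x-z\|$ for all $z\in\Lambda'$.

The functions $x\mapsto\nu(sx)/s$ are uniformly Lipschitz, so they converge uniformly on the unit sphere. In other words, $\|y\|=(1+o(1))\nu(y)$ as $y\to0$ in $U$. Now cut a geodesic from $0$ to $x$ into $j$ equal pieces. This writes $x\equiv y_1+\dots+y_j$ modulo $\Lambda'$, with $\nu(y_i)=\nu(x)/j$. Choose each $y_i$ of least norm in its class. Since $\nu$ is continuous on the compact group $U/\Lambda'$ and vanishes only at $0$, we have $\max_i\|y_i\|\to0$ as $j\to\infty$. Therefore
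$$\min_{z\in\Lambda'}\|x-z\|\le\sum_i\|y_i\|=(1+o(1))\,\nu(x),$$
and we let $j\to\infty$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:dim}}\label{sec:proofs}

\subsection{Main step: reduction to nilpotent groups}\label{sec:nilpotent}

\begin{proposition}\label{prop:nilpotent}
For every integer $p\ge1$ there are $k$ and $r_0$ with the following property. If $r\ge r_0$ is a power of $2$ and $|X|\le r^p$, then $G$ has a subgroup $\Gamma$ such that
\begin{itemize}
\item[(i)] every vertex is within distance $r$ of the orbit $\Gamma e$;
\item[(ii)] every element of $\gamma_k(\Gamma)$ has length at most $2r^2$.
\end{itemize}
\end{proposition}

For the rest of this subsection we assume that $|X|\le r^p$, where $r=2^m$ is large in terms of $p$, and we set
$$J=16^p,\qquad \eta=J^{-m/2}=r^{-2p},\qquad \theta=r^{-3p/2}.$$
The proof uses four lemmas.

\begin{lemma}[A bump function]\label{lem:bump}
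There are a function $v\ge0$ on $X$, of sum $1$ and supported in $B(r^2)$, and a subspace $W\subset\ell^2(X)$ of dimension less than $J$, such that $gv$ is within distance $\eta$ of $W$ whenever $|g|\le r$.
\end{lemma}

\begin{proof}
Let $A_t$ be the operator on $\ell^2(X)$ defined by $A_t\one_x=\one_{B(x,t)}/|B(t)|$. It commutes with $G$. It restricts to an operator $T_t:\ell^2(B(t))\to\ell^2(B(2t))$, whose squared Hilbert--Schmidt norm is
$$\sum_{x\in B(t)}\|A_t\one_x\|^2=|B(t)|\cdot\frac1{|B(t)|}=1.$$
Consider the product of $m$ factors
$$T=T_{r^2/2}\cdots T_{4r}\,T_{2r}\,T_r:\ \ell^2(B(r))\longrightarrow\ell^2(B(r^2)),$$
and put $v=T\one_e$. Then $v\ge0$ has sum $1$, and $gv=T\one_{ge}$ whenever $|g|\le r$.

Write $\sigma_1\ge\sigma_2\ge\cdots$ for the singular values of an operator, completed by zeros. The product $\sigma_1\cdots\sigma_J$ is the norm of the $J$-th exterior power of the operator, so it is submultiplicative (this is Horn's inequality \cite{Ho}). For each $T_t$ we have $\sum_i\sigma_i^2=1$, so $\sigma_1\cdots\sigma_J\le J^{-J/2}$ by the inequality of arithmetic and geometric means. Hence
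$$\sigma_J(T)^J\le\sigma_1(T)\cdots\sigma_J(T)\le J^{-Jm/2}=\eta^J.$$
By the singular value decomposition, there is a subspace $W$ of dimension less than $J$ such that $T$ maps every unit vector to within $\sigma_J(T)\le\eta$ of $W$.
\end{proof}

Fix such $v$ and $W$, and note that $r^{-p/2}\le|X|^{-1/2}\le\|v\|\le1$. Let $\CC_t$ be the convex hull of the vectors $\pm gv$ with $|g|\le t$. If $u\in\CC_t$, then both $gu$ and $\frac12(g-1)u$ belong to $\CC_{t+|g|}$. Every vector of $\CC_r$ is within $\eta$ of $W$.

\begin{definition}
Let $0<\delta\le1$. An element $s\in G$ is {\em $\delta$-small} if
$$\|su-u\|\le\delta\|u\|+4\eta\qquad\text{for all }u\in\CC_{r/2}.$$
\end{definition}

\begin{lemma}[Many elements are small]\label{lem:pigeon}
The elements of $G$ of length at most $r/2$ can be divided into at most $(5/\delta)^{J^2}$ classes so that $h^{-1}g$ is $\delta$-small whenever $g$ and $h$ are in the same class.
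\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection onto $W$. For the operator norm, the operators $PgP$ lie in the unit ball of a space of dimension at most $J^2$. By comparing volumes, this ball can be covered by at most $(1+4/\delta)^{J^2}\le(5/\delta)^{J^2}$ balls of radius $\delta/2$. So we can choose the classes such that $\|PgP-PhP\|\le\delta$ within each of them.

If $|g|\le r/2$ and $u\in\CC_{r/2}$, then $u$ and $gu$ are both within $\eta$ of $W$, so
$$\|gu-PgPu\|\le\|gu-Pgu\|+\|Pg(u-Pu)\|\le2\eta.$$
For $g$ and $h$ in the same class we get $\|h^{-1}gu-u\|=\|gu-hu\|\le\delta\|u\|+4\eta$.
\end{proof}

\begin{lemma}[Commutators are much smaller]\label{lem:comm}
Let $S$ be a set of $\delta$-small elements of length at most $t$, and suppose that $4^jt\le r/2$. Then every $c\in S^{[j]}$ satisfies
$$\|cu-u\|\le10^j\bigl(\delta^j\|u\|+\eta\bigr)\qquad\text{for all }u\in\CC_{r/2-4^jt}.$$
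\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=1$ being clear. Let $s\in S$, $c\in S^{[j]}$ and $u\in\CC_{r/2-4^{j+1}t}$. We have
$$\|[s,c]u-u\|=\|scu-csu\|\le\|(s-1)(c-1)u\|+\|(c-1)(s-1)u\|.$$
The vectors $u$, $\frac12(c-1)u$ and $\frac12(s-1)u$ all lie in $\CC_{r/2-4^jt}$. So both the smallness of $s$ and the induction hypothesis apply to them, and give
\begin{align*}
\|(s-1)(c-1)u\|&\le\delta\|(c-1)u\|+8\eta\le10^j\bigl(\delta^{j+1}\|u\|+\eta\bigr)+8\eta,\\
\|(c-1)(s-1)u\|&\le10^j\bigl(\delta^j\|(s-1)u\|+2\eta\bigr)\le10^j\bigl(\delta^{j+1}\|u\|+6\eta\bigr).
\end{align*}
The sum is at most $10^{j+1}(\delta^{j+1}\|u\|+\eta)$.
\end{proof}

For an integer $0\le t\le r/4$, let $N_t$ be the subgroup generated by the symmetric set
$$E_t=\{h\in G:\ \|hgv-gv\|\le\theta\ \text{ whenever }|g|\le t\}.$$
These subgroups decrease as $t$ increases.

\begin{lemma}[A normal subgroup of short elements]\label{lem:normal}
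Every element of $N_0$ has length at most $2r^2$, and $N_t$ is normal in $G$ for some $t<r/4$.
\end{lemma}

\begin{proof}
Let $h\in N_0$. The orbit $N_0e$ has at most $|X|$ points and is connected by the generators $E_0$. Hence $he=h'e$ for some product $h'$ of fewer than $|X|$ elements of $E_0$. By the triangle inequality,
$$\|h'v-v\|\le|X|\,\theta\le r^{-p/2}\le\|v\|.$$
If $h'v$ and $v$ had disjoint supports, the left side would equal $\sqrt2\,\|v\|$. So $B(h'e,r^2)$ meets $B(r^2)$, and $|h|=|h'|\le2r^2$.

For the second statement, apply Lemma~\ref{lem:pigeon} with $\delta=\eta$. Since $5\eta\le\theta$ for large $r$, all $\eta$-small elements belong to $E_{r/4}$. Thus the stabilizer of $e$, whose elements have length $0$, meets at most $(5/\eta)^{J^2}$ left cosets of $N_{r/4}$. This stabilizer has index $|X|$, so for large $r$
$$[G:N_{r/4}]\le r^p\,(5r^{2p})^{J^2}<2^{r/4}.$$
The inclusions $N_0\supset N_1\supset\dots\supset N_{r/4}$ therefore cannot all be strict: $N_t=N_{t+1}$ for some $t<r/4$. If $|a|\le1$, then $a^{-1}E_{t+1}a\subset E_t$ by definition, and so $a^{-1}N_ta\subset N_t$. Such elements $a$ generate $G$, so $N_t$ is normal.
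\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nilpotent}]
Take $\delta=r^{-1/(2J^2)}$ and $k=4pJ^2$, so that $\delta^k=\eta$. Let $M\le5^{J^2}\sqrt r$ be the number of classes given by Lemma~\ref{lem:pigeon} for this $\delta$. Since $J$ and $k$ depend only on $p$, for large $r$ we have
$$4^k\cdot2M\le r/4\qquad\text{and}\qquad2\cdot10^k\eta\le\theta.$$
Let $S$ be the set of $\delta$-small elements of length at most $2M$, and let $\Gamma=\langle S\rangle$.

(i) Suppose that some vertex is at distance at least $M$ from $\Gamma e$. Take a shortest path from $\Gamma e$ to this vertex, and translate it by an element of $\Gamma$ so that it starts at $e$. Its first vertices $x_0,\dots,x_M$ satisfy $d(x_i,\Gamma e)=d(x_i,e)=i$. Choose $g_i\in G$ with $g_ix_i=e$, so that $|g_i|=i$. Two of these $M+1$ elements, say $g_i$ and $g_j$, are in the same class. Then $g_j^{-1}g_i$ belongs to $S$ and maps $x_i$ to $x_j$. This is impossible, since $\Gamma$ preserves the distance to $\Gamma e$. As $M\le r$, this proves (i).

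(ii) Let $c\in S^{[k]}$ and $|g|\le r/4$. Lemma~\ref{lem:comm}, with $t=2M$ and $u=gv$, gives
$$\|cgv-gv\|\le10^k(\delta^k+\eta)\le\theta.$$
So $S^{[k]}\subset E_{r/4}$. The normal subgroup of Lemma~\ref{lem:normal} thus contains $S^{[k]}$, and hence $\gamma_k(\Gamma)$. It is contained in $N_0$, whose elements have length at most $2r^2$.
\end{proof}

\subsection{Reduction to abelian groups of bounded rank}\label{sec:abelian}

\begin{proposition}\label{prop:abelian}
Let $p\ge1$ be an integer, let $K=2^p$, and suppose that $|X|$ is large in terms of $p$. There are a positive integer $\rho\le32|X|^{5/p}$ and elements $f_1,\dots,f_K\in G$ such that, with $L=\lceil D/\rho\rceil$ and $H=\langle f_1,\dots,f_K\rangle$,
\begin{itemize}
\item[(i)] $|f_i|\le5\rho$ for all $i$;
\item[(ii)] every vertex is within $3\rho$ of $we$ for some product $w$ of at most $L$ of the $f_i$, repetitions being allowed;
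\item[(iii)] every element of $[H,H]$ has length $O_p(\rho\sqrt L)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $r=2^m$ be the least power of $2$ with $r^p\ge|X|$, and let $k$ and $\Gamma$ be given by Proposition~\ref{prop:nilpotent}. As $\rho$ runs over the $m$ values $2r^2\cdot6^i$, $0\le i<m$, the ratios $|B(6\rho)|/|B(\rho)|$ have product at most $|X|\le K^m$. Fix one of these values for which the ratio is at most $K$. Then
$$2r^2\le\rho\le r^5\le32|X|^{5/p}.$$

Let $F$ be a maximal set of elements $f\in\Gamma$ of length at most $5\rho$ such that the vertices $fe$ are at mutual distances greater than $2\rho$. The balls $B(fe,\rho)$ are disjoint and lie in $B(6\rho)$, so $|F|\le K$. List $F$ as $f_1,\dots,f_K$, with repetitions if necessary. Then (i) holds.

(ii) A vertex $y\in B(4\rho)$ is within $r\le\rho$ of $ge$ for some $g\in\Gamma$, and then $|g|\le5\rho$. By maximality, $y$ is within $3\rho$ of $fe$ for some $f\in F$. Now let $x\in B((4+j)\rho)$ with $j\ge0$. Choose $y\in B(4\rho)$ within $j\rho$ of $x$, and choose $f$ as above. Then $f^{-1}x\in B((3+j)\rho)$. Since $X=B(L\rho)$, at most $L$ such steps bring any vertex into $B(3\rho)$, which proves (ii).

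(iii) Write $H_j=\gamma_j(H)$. The elements of $H_k\subset\gamma_k(\Gamma)$ have length at most $2r^2\le\rho$. It is therefore enough to show that, for $1\le j\le k-2$, every $h\in H_{j+1}$ is congruent modulo $H_{j+2}$ to an element of length $O_p(\rho\sqrt L)$. By \S\ref{sec:comm},
$$h\equiv\prod_{c\in F^{[j]}}[g_c,c]\pmod{H_{j+2}}$$
for some $g_c\in H$. There are at most $K^j=O_p(1)$ factors, and each $c$ has length $O_p(\rho)$.

Consider one factor $[g,c]$. By (ii) applied to $ge$, we have $g=wb$, where $w$ is a product of at most $L$ of the $f_i$, and $b\in H$ has length at most $3\rho$. Let $t=\lceil\sqrt L\,\rceil$, and write the number of occurrences of $f_i$ in $w$ as $\alpha_it+\beta_i$ with $0\le\alpha_i,\beta_i\le t$. By bilinearity,
$$[g,c]\equiv[b,c]\,\prod_{i=1}^K\,[f_i^{\alpha_i},c^{\,t}]\,[f_i^{\beta_i},c]\pmod{H_{j+2}},$$
and the right side has length $O_p(\rho t)$.
\end{proof}

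\subsection{The limit is a torus with a Finsler metric}\label{sec:torus}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix an integer $p>5q$, and apply Proposition~\ref{prop:abelian} to $X_n$ for all large $n$. The number $K$ is fixed, while $D$, $\rho$, $L$, $H$ and the $f_i$ depend on $n$. By hypothesis, $D\to\infty$ and $\rho=O(D^{5q/p})=o(D)$. Hence $\rho L\le2D$ for large $n$, and $\rho\sqrt L=o(D)$. By (iii),
\begin{equation}\label{eq:cong}
d(ge,g'e)=o(D)\quad\text{whenever $g,g'\in H$ are congruent modulo }[H,H].
\end{equation}
Here and below, the error terms are uniform in all variables other than $n$.

For $z\in\Z^K$ put $\phi_n(z)=f_1^{z_1}\cdots f_K^{z_K}$. Modulo $[H,H]$, the map $\phi_n$ is a homomorphism. For $x\in\R^K$ put
$$\Phi_n(x)=\phi_n(\lfloor Lx\rfloor)\,e\in X_n,\qquad\nu_n(x)=d(e,\Phi_n(x))/D\in[0,1],$$
where integer parts are taken in each coordinate. Let $Q=[0,1]^K$. We have the following three properties.
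\begin{itemize}
\item[(a)] $d(\Phi_n(x),\Phi_n(y))/D=\nu_n(y-x)+o(1)$. Indeed, $\lfloor Ly\rfloor-\lfloor Lx\rfloor$ differs from $\lfloor L(y-x)\rfloor$ by a vector of $\{0,1\}^K$, so this follows from (i) and \eqref{eq:cong}.
\item[(b)] $\nu_n(x)\le5\rho(L\|x\|_1+K)/D\le10\|x\|_1+o(1)$, by (i).
\item[(c)] $\Phi_n(Q)$ is $o(D)$-dense in $X_n$. Indeed, each product $w$ in (ii) is congruent modulo $[H,H]$ to $\phi_n(z)$ for some $z\in\{0,\dots,L\}^K$, and \eqref{eq:cong} applies.
\end{itemize}

Pass to a subsequence along which $\nu_n$ converges at every point of $\Q^K$. By (a) and (b), $|\nu_n(x)-\nu_n(y)|\le10\|x-y\|_1+o(1)$. So $\nu_n$ converges, uniformly on bounded sets, to a function $\nu$ with $\nu(x)\le10\|x\|_1$. By (a), $\nu$ is even and subadditive. Let $\Lambda=\nu^{-1}(0)$, and equip $Y=\R^K/\Lambda$ with the metric $\nu(y-x)$.

Given $x\in\R^K$, properties (a) and (c) provide points $y_n\in Q$ with $\nu_n(x-y_n)\to0$. A cluster point $y\in Q$ of this sequence satisfies $x-y\in\Lambda$. Thus $Q$ maps onto $Y$, and $Y$ is compact, both for the quotient topology and for its metric. By (a), (c) and \S\ref{sec:GH}, $Y$ is the scaling limit of our subsequence. In particular it is geodesic. By Lemma~\ref{lem:finsler}, it is a torus of dimension at most $K$ with an invariant Finsler metric.
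\end{proof}

\subsection{Bound on the dimension}\label{sec:dim}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Run the preceding proof with $p$ so large that $q/(1-5q/p)<\lfloor q\rfloor+1$. Let $j=\dim Y$. In Lemma~\ref{lem:finsler} we may take for $U$ a coordinate subspace $\R^j\subset\R^K$. Since $\Lambda\cap U$ is discrete, there is $a>0$ such that $\nu$ has a positive minimum on the shell
$$\Sigma=\{x\in U:\ a/2\le\|x\|_\infty\le a\}.$$

We claim that for large $n$ the vertices $\phi_n(z)e$, with $z\in\Z^j\cap[0,aL]^j$, are distinct. Suppose that $\phi_n(z)e=\phi_n(z')e$ with $y=z'-z\ne0$. For $i=\lfloor aL/\|y\|_\infty\rfloor$ we have $iy/L\in\Sigma$. On the other hand, $\phi_n(iy)$ is congruent modulo $[H,H]$ to $(\phi_n(z)^{-1}\phi_n(z'))^i$, which fixes $e$. So $\nu_n(iy/L)=o(1)$ by \eqref{eq:cong}. For large $n$, this contradicts the uniform convergence of $\nu_n$ on $\Sigma$.

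Hence $(aL)^j\le|X_n|=O(D^q)$. Since $L\ge D/\rho$ and $\rho=O(D^{5q/p})$, it follows that $j(1-5q/p)\le q$. As $j$ is an integer, our choice of $p$ gives $j\le q$.
\end{proof}

\section{Further remarks and open problems}\label{sec:further}

\subsection{Infinite groups}

Although we do not need it, Section~\ref{sec:nilpotent} also gives Gromov's polynomial growth theorem \cite{Gr}, with the single scale hypothesis of \cite{ST}. Let $G$ now be a finitely generated group acting on its Cayley graph $X$, and assume that $|B(2r^2)|\le r^p$ for one sufficiently large power of two $r$. The bound $\|v\|\ge r^{-p/2}$ still holds, and only the proof of Lemma~\ref{lem:normal} has to be adjusted. Products of at most $r^p$ elements of $E_0$ move $v$ by at most $\|v\|$, so they lie in $B(2r^2)$. The increasing sets $E_0^i$ must then stop growing for some $i<r^p$, and $N_0\subset B(2r^2)$. The bound $|N_0|<2^{r/4}$ replaces the bound on the index. We obtain a subgroup $\Gamma$ of finite index with $\gamma_k(\Gamma)$ finite. The centralizer of $\gamma_k(\Gamma)$ in $\Gamma$ is nilpotent and has finite index in $G$.

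\subsection{Two questions}

Two known refinements of Theorem~\ref{thm:main} are not covered by our argument.
\begin{itemize}
\item The theorem remains true for graphs of diameter tending to infinity that satisfy only $|X_n|=O(\deg(X_n)\diam(X_n)^q)$; see \cite{TT1}. Does this version have an elementary proof? The first part of Lemma~\ref{lem:normal} needs a bound on $|X|$ itself.
\item For graphs of bounded degree, the limiting norm is polyhedral \cite[Theorem 2]{BFT}. Can this be recovered by the present method? One would first want the subgroup $\Gamma$ of Proposition~\ref{prop:nilpotent} to have bounded index.
\end{itemize}

\end{document}
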